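\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Hs}{{\mathcal H}}
\newcommand{\T}{{\mathsf T}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\di}{{\rm d}}
\newcommand{\dv}[2]{\langle #1,#2\rangle}

\newcounter{theorem}
\newcounter{lemma}
\newcounter{defin}
\newcommand{\theorem}{\medskip\par\refstepcounter{theorem}{\bf Theorem \arabic{theorem}. }}
\newcommand{\lemma}{\medskip\par\refstepcounter{lemma}{\bf Lemma \arabic{lemma}. }}
\newcommand{\defin}{\medskip\par\refstepcounter{defin}{\bf Definition \arabic{defin}. }}

\begin{document}
\title{Euclidean reconstruction without growth conditions\\ in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
Abstract
\end{center}
The linear growth condition of Osterwalder and Schrader is shown to be
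redundant for Euclidean fields given by probability measures in space-time
dimension $d\geq 3$. Every Euclidean invariant, reflection positive, ergodic
measure on the space of distributions with a finite moment of some order $q>2$
has Schwinger functions of all orders at noncoincident points. They satisfy the
linear growth condition and therefore define a tempered Wightman field. If all
moments are finite, the Wightman field exists without the ergodicity
assumption. These results are derived from a universal inequality that bounds
the joint probability of events in well separated balls by a product of powers
of their probabilities.

\section{Introduction}

The axioms proposed by Osterwalder and Schrader in~\cite{OS1} require the
Schwinger functions $S_N$ to be tempered, Euclidean invariant, reflection
positive, symmetric, and clustering. The original derivation of the Wightman
axioms from these properties contained an error. The corrected
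theorem~\cite{OS2} assumes in addition the {\it linear growth condition}
\begin{equation}
|S_N(f)|\leq \alpha\,(N!)^\beta\,|f|_{sN},\qquad
|f|_p=\sup_{x,\,|\mu|\leq p}(1+|x|^2)^{p/2}|\partial^\mu f(x)|.
\label{lg}
\end{equation}
Here $\alpha,\beta,s$ do not depend on $N$, and $f$ runs over the space
${}^0\mathcal S(\R^{dN})$ of Schwartz functions that vanish with all
derivatives wherever two arguments coincide. Glaser~\cite{Glaser} explained why
some such hypothesis seems unavoidable: the continuation of a single $S_N$ to
real time takes infinitely many steps, which involve Schwinger functions of
ever higher order.

One can replace~(\ref{lg}) by the requirement that each $S_N$ be a Laplace
transform~\cite{OS2}, or by the weak spectral condition of
Zinoviev~\cite{Zin}, but these are hard to check. One can also admit Wightman
functions that are not tempered~\cite{CT,NM,Schmidt}. In this direction,
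Smirnov~\cite{Smirnov} obtained a reconstruction theorem for indefinite metric
fields with arbitrarily singular infrared behavior. He used a Laplace transform
condition and left aside the analogue of~(\ref{lg}), observing that the
relevant infrared singular models all violate positivity. For Schwinger
functions that come from a probability measure, as is usual in constructive
field theory, there are the reconstruction theorems
of~\cite{Nelson,Heg,Fr74,GJ}. Each has a regularity hypothesis of its own, such
as the bound $\E e^{\phi(f)}\leq\exp c(\|f\|_1+\|f\|_p^p)$ of~\cite{GJ}. In
conformal field theory, temperedness of the Wightman functions of at most four
scalar fields has been derived from the operator product expansion, without
using~(\ref{lg})~\cite{KQR}.

In this paper, we show that for measures in dimension $d\geq3$, and in
particular for $d=4$, no growth or regularity hypothesis of this kind is
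needed. Invariance, reflection positivity, ergodicity, and one finite moment of
order $q>2$ imply~(\ref{lg}). No mass gap, Markov property, or correlation
inequality is assumed, and even the existence of the higher Schwinger functions
is part of the conclusion. Thus, in this setting, positivity excludes
nontempered real-time behavior, both infrared and ultraviolet. The measure is
essential for our method, and we do not settle the question for abstract
sequences $S_N$ that do not come from a reflection positive measure.

The argument runs as follows. High moments can be too large only if a rare
local event becomes much more likely after conditioning on other rare events at
a distance. In that case there is a state of low energy in which a certain
bounded, almost local observable takes a value far from its vacuum value. We
call this observable a {\it detector}. Far from the conditioning events, the
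detector must return to its vacuum value. For $d\geq3$, this change costs more
energy than the state has.

Several ingredients have classical precedents. We use the method of multiple
reflections~\cite{GJ}. The energy estimate is modeled on the $\nabla\phi$-bound
for canonical fields~\cite{Herbst} and the infrared bound~\cite{FSS}, and it is
close in spirit to Buchholz's estimates for local operators~\cite{Buchholz}.
The proof that the detector responds is a quantitative form of an analyticity
argument of Borchers~\cite{Borchers}.

In Sec.~\ref{s2}, we associate operators with bounded local random variables
and prove that they almost commute at space-like separation. Detectors are
constructed in Sec.~\ref{s3}, and their expectation values in states of low
energy are studied in Sec.~\ref{s4}. In Sec.~\ref{s5}, we prove the inequality
for rare events (Theorem~\ref{t1}). The main results, Theorems~\ref{t2}
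and~\ref{t3}, are derived from it in Sec.~\ref{s6}. Their scope is discussed in
Sec.~\ref{s7}. Two routine arguments are placed in Appendices~A and~B.

\section{Transfer operators and locality}
\label{s2}

Let $\nu$ be a probability measure on the space $\mathcal D'(\R^d)$ of real
distributions, $\phi$ the coordinate field, and $\E$ the expectation. We write
$x=(x^0,\bx)$ and $e_0=(1,\mathbf 0)$, and identify $\bx$ with $(0,\bx)$. A
random variable $F$ is {\it localized} in an open set $O$ if it is measurable
with respect to the $\phi(f)$ with $f$ supported in $O$. It is {\it local} if
$O$ can be taken bounded. Its translate, localized in $O+x$, is denoted by
$F_x$, and its image under the reflection $x^0\to-x^0$ by $\theta F$.

\defin
\label{d1}
We call $\nu$ a Euclidean measure if it is invariant under all isometries of
$\R^d$ and $\E(\overline{\theta F}\,F)\geq0$ for every bounded $F$ localized in
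the half-space $x^0>0$. It is called ergodic if the time translations act
ergodically.\footnote{This is equivalent to ergodicity under the whole
Euclidean group, see Appendix~B.}

\medskip
The form $\dv{[F]}{[G]}=\E(\overline{\theta F}\,G)$ on variables localized in
$x^0>0$ defines the physical Hilbert space $\Hs$, with vacuum $\Omega=[1]$. We
need the following known facts, none of which requires any moments.
\begin{itemize}
\item[(I)] There are commuting self-adjoint operators $H\geq0$ and $\mathbf P$
such that $[F_x]=e^{-x^0H+i\bx\mathbf P}[F]$ for $x^0\geq0$.
\item[(II)] The group $U(x)=e^{ix^0H+i\bx\mathbf P}$ extends to a continuous
unitary representation of the Poincar\'e group, and $|\mathbf P|\leq H$
\cite{KL,FOS}.
\item[(III)] Let $\Pi_E$ be the spectral projection of $H$ for $[0,E]$. For
$\bx\neq0$, the operators $U(t\bx)$ tend weakly to $\Pi_0$ as
$t\to\infty$~\cite{Maison}. If $\nu$ is ergodic, then $\Pi_0$ is the projection
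onto $\Omega$, by the mean ergodic theorem.
\end{itemize}
For real $p$, let $\Hs_p$ be the Hilbert space with norm $\|e^{pH}\Psi\|$. For
an operator $Z$ between such spaces, we put
$$
Z(x)=U(x)ZU(-x),\qquad \|Z\|_{(p)}=\|e^{-pH}Ze^{-pH}\|.
$$

A bounded variable $Y$ localized in a slab $s<x^0<t$ defines a transfer
operator $\T_{s,t}(Y)[V]=[Y_{-se_0}V_{(t-s)e_0}]$. Transfer operators of
adjacent slabs multiply, $\T_{s,t}(1)=e^{-(t-s)H}$, and
$\T_{s,t}(Y)^*=\T_{-t,-s}(\overline{\theta Y})$. Repeated use of the Schwarz
inequality gives, for $\T=\T_{s,t}(Y)$,
\begin{equation}
\|\T\|\leq\sup_V\,\limsup_{J\to\infty}\,\dv{[V]}{(\T^*\T)^J[V]}^{1/2J},
\label{mr}
\end{equation}
where $V$ runs over the bounded local variables in $x^0>0$. The scalar product
in~(\ref{mr}) is the expectation of a chain: $2J$ equally spaced time
translates of $\overline{\theta Y}$ and $Y$, with $\overline{\theta V}$ at one
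end and a translate of $V$ at the other. In particular,
$\|\T\|\leq\|Y\|_\infty$.

\defin
\label{d2}
Let $\mathcal B$ be the set of real variables $F$ localized in the ball $|x|<1$
such that $|F|\leq1$ and $\theta F=F$. For $F\in\mathcal B$, we define the
symmetric maps from $\Hs_1$ to $\Hs_{-1}$
$$
\hat F=e^H\,\T_{-1,1}(F)\,e^H,\qquad
a=\int\gamma(t)\hat F(te_0)\,\di t,\qquad
\gamma(t)=\frac1{200\cosh(\pi t/200)}.
$$

The function $\gamma$ is holomorphic for $|\mathrm{Im}\,t|<100$, and its
Fourier transform is $1/\cosh(100\omega)$. Shifting the contour to
$\mathrm{Im}\,t=p+1$ shows that
\begin{equation}
\|a\|_{\Hs_{p+2}\to\Hs_p}\leq C\qquad(|p|\leq50).
\label{a1}
\end{equation}
The formula for the Fourier transform gives
\begin{equation}
\|a\Omega\|\leq2\|F\|_{L^2(\nu)},\qquad
2\hat F=e^{100H}ae^{-100H}+e^{-100H}ae^{100H},
\label{a2}
\end{equation}
where the last identity holds between vectors of $\Hs_{101}$. In this section,
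the positive constants $C,c$ are absolute.

\lemma
\label{l1}
{\it If $F,G\in\mathcal B$ and $a$ corresponds to $F$, then
$$
\|[a(x),\hat G]\|_{(12)}\leq C\min\bigl(1,e^{c(4|x^0|-|\bx|)}\bigr).
$$

Proof.} By~(\ref{a1}), the left-hand side is bounded, so we can assume
$|\bx|\geq\max(20,4|x^0|)$. Let $\Gamma$ be the rectangle
$|\mathrm{Re}\,z|<4$, $|\mathrm{Im}\,z|<|\bx|/3$, and let $\mathcal K$ be the
set of holomorphic functions on $\Gamma$ of modulus at most one. For finitely
many real $z_j\in\Gamma$ and complex $c_j$, put
$$
Y=\sum\nolimits_j c_jF_{(z_j,\bx)}\,G,\qquad
b=\sup_{k\in\mathcal K}\Bigl|\sum\nolimits_j c_jk(z_j)\Bigr|.
$$
We claim that
\begin{equation}
\|\T_{-12,12}(Y)\|\leq b.
\label{tilt}
\end{equation}

To see this, we evaluate the chain in~(\ref{mr}) using the tilted time axis
$e_0\cos\alpha+(\bx/|\bx|)\sin\alpha$, where $\sin\alpha=10/|\bx|\leq1/2$. In
the new frame, $Y$ is localized between the times $-1$ and $19$. Its transfer
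operator for this slab is $\sum c_jM(z_j)$, where
$$
M(z)=B_1\,e^{-(8+z\cos\alpha)H+i\xi(z)P}\,B_2\,e^{-(8-z\cos\alpha)H-i\xi(z)P},
\qquad \xi(z)=|\bx|\cos\alpha-z\sin\alpha.
$$
Here $P$ is a component of $\mathbf P$, and the contractions $B_1,B_2$ are the
transfer operators of the rotated $G$ and $F$. By~(II), $M(z)$ is a holomorphic
family of contractions on $\Gamma$. Hence $\|\sum c_jM(z_j)\|\leq b$. The same
bound holds for $\overline{\theta Y}$, because $\Gamma$ is invariant under
$z\to-\bar z$. Successive members of the chain are displaced by
$24\cos\alpha>20$ in the new time, so their slabs are disjoint. All but a
bounded number of these slabs lie between the localization regions of the two
ends. The expectation of the chain is therefore at most $C'b^{2J-J_0}$, with
$C'$ and $J_0$ independent of $J$. This proves~(\ref{tilt}).

Now let $m(z)$, $-4<z<4$, be a matrix element of $\T_{-12,12}(F_{(z,\bx)}G)$
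between unit vectors. By~(\ref{tilt}) and the bipolar theorem, $m$ agrees with
an element of $\mathcal K$ on each finite set. Since $\mathcal K$ is compact,
$m$ extends to an element of $\mathcal K$. For $z>2$ and $z<-2$, the operator
$\T_{-12,12}(F_{(z,\bx)}G)$ equals, respectively,
$$
e^{-12H}\hat G\,\hat F(iz,\bx)e^{-12H}\quad\mbox{and}\quad
e^{-12H}\hat F(iz,\bx)\,\hat Ge^{-12H}.
$$
So $m$ also extends, with $|m|\leq1$, to the strips $2<|\mathrm{Re}\,z|<4$. The
corresponding matrix element of $e^{-12H}[\hat G,a(x)]e^{-12H}$ is
$$
\Bigl(\int_{\mathrm{Im}\,t=3}-\int_{\mathrm{Im}\,t=-3}\Bigr)
\gamma(t-x^0)\,m(-it)\,\di t.
$$
By Cauchy's theorem, the parts of the two lines with
$|\mathrm{Re}\,t|\leq|\bx|/4$ can be replaced by two vertical segments. On the
new contour $|\mathrm{Re}\,t-x^0|\geq|\bx|/4-|x^0|$, and the exponential decay
of $\gamma$ completes the proof.

\section{Detectors}
\label{s3}

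We fix $0<\epsilon<1$. In Secs.~\ref{s3}--\ref{s5}, constants depend only on
$d$ and $\epsilon$. Let
$$
g(x)=\prod\nolimits_{\mu=0}^{d-1}\frac1{\pi\sigma\cosh(x^\mu/\sigma)}.
$$
This is a probability density, and for complex $z$ with $|z|\leq c_0\sigma$,
\begin{equation}
|g(x-z)/g(x)-1|\leq C|z|/\sigma\leq1/2.
\label{g}
\end{equation}
We put $\sigma_0=1000/c_0$, enlarging it when necessary. For such $z$, the
operator $A(z)=\int g(x-z)\,a(x)^2\,\di x$ is bounded from $\Hs_{p+4}$ to
$\Hs_p$ if $|p|\leq40$. Let $A\geq0$ be the Friedrichs extension of $A(0)$ from
the domain $\Hs_4$.

\defin
\label{d3}
Let $F\in\mathcal B$, $n\geq1$, and $\sigma_0\leq\sigma\leq e^n$. The detector
of $F$ with parameters $n,\sigma$ is the operator
$$
X=\frac1{\epsilon n}\int_{s_0}^{s_1}\frac{A}{A+s}\,\frac{\di s}s,\qquad
s_0=e^{-(2+5\epsilon)n},\quad s_1=e^{-(2+4\epsilon)n}.
$$

The spectral theorem and~(\ref{a2}) give
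\begin{equation}
\tfrac12\,\mathbf 1(A>s_1)\leq X\leq1,\qquad
\dv{\Omega}{X\Omega}\leq4\|F\|^2_{L^2(\nu)}/s_0.
\label{X0}
\end{equation}

\lemma
\label{l2}
{\it The function $X(x)$ extends holomorphically to $|z|<c_0\sigma$. For
complex $z,z'$ with $|z|,|z'|\leq100$,
\begin{equation}
\|X(z)-X\|\leq\frac{C|z|}{n\sigma},\qquad
\|[X(z),X(z')]\|\leq\frac C{n^2\sigma}.
\label{X1}
\end{equation}
If $Z$ is $a$, $X(z')$, or $\hat G$ with $G\in\mathcal B$, then for real $x$,
\begin{equation}
\|[X(x+z),Z]\|_{(16)}\leq Ce^{14n}\eta(x),\qquad
\eta(x)=\exp\frac{4|x^0|-|\bx|}{10\sigma}.
\label{X2}
\end{equation}

Proof.} By~(\ref{g}), the quadratic form of $A(z)$ equals
$A^{1/2}(1+K(z))A^{1/2}$, where $K(z)$ is holomorphic and
$\|K(z)\|\leq C|z|/\sigma\leq1/2$. Put $R_s=(A+s)^{-1}$, $X_s=AR_s$, and
$$
R_s(z)=R_s^{1/2}\bigl(1+X_s^{1/2}K(z)X_s^{1/2}\bigr)^{-1}R_s^{1/2}.
$$
This function is holomorphic and bounded by $2/s$. For real $z$, it is the
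resolvent of the translated form, that is, $U(z)R_sU(-z)$. Since
$X_s=1-sR_s$, we obtain the continuation of $X$ and the formula
$$
X(z)-X=\frac1{\epsilon n}\int_{s_0}^{s_1}h_sK_sh_s\,\frac{\di s}s,\qquad
h_s=\frac{(sA)^{1/2}}{A+s},\quad K_s=K(z)\bigl(1+X_sK(z)\bigr)^{-1}.
$$
Here $\|K_s\|\leq C|z|/\sigma$. For self-adjoint $u_s,v_s$, the Schwarz
inequality gives
$$
\Bigl\|\int u_sK_sv_s\,\frac{\di s}s\Bigr\|\leq\sup_s\|K_s\|\,
\Bigl\|\int u_s^2\,\frac{\di s}s\Bigr\|^{1/2}
\Bigl\|\int v_s^2\,\frac{\di s}s\Bigr\|^{1/2}.
$$
As $\int_0^\infty h_s^2\,\di s/s\leq1$, the first bound in~(\ref{X1}) follows.
Next, $X=\chi(A)$ for a function satisfying
$|\chi(t)-\chi(s)|\leq|\log(t/s)|/\epsilon n$. Thus $u_s=(X-\chi(s))h_s$ obeys
$\int u_s^2\,\di s/s\leq C/n^2$. Since
$[X,h_sK_sh_s]=u_sK_sh_s-h_sK_su_s$, we get $\|[X,X(z)]\|\leq C/n^2\sigma$.
Together with the first bound, this gives the second.

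We turn to~(\ref{X2}). For $\sigma_0$ large, Lemma~\ref{l1} gives
$\|[a(x),\hat G]\|_{(12)}\leq C\eta(x)$. Convolution with $\gamma$ in time, or
with $g$, increases $\eta$ by at most a constant factor. Hence the same bound
holds for $[a(x),a]$. The Leibniz rule, (\ref{a1}), and~(\ref{g}) now yield
$$
\|[A(x+z),Z]\|_{(16)}\leq C\eta(x)\quad\mbox{for } Z=\hat G,\ a,\ A(z').
$$
By analyticity, $e^{pH}R_s(z)e^{-pH}=R_s(z-ipe_0)$. So $R_s(z)$ has norm at
most $2/s$ on each $\Hs_p$ with $|p|\leq50$. The identities
$R_s(z)(A(z)+s)=(A(z)+s)R_s(z)=1$ hold on $\Hs_4$, and extend by continuity to
$\Hs_p$ with $|p|\leq30$. We can therefore use
$[R_s,Z]=-R_s[A,Z]R_s$ at the point $x+z$. For $Z=X(z')$, we use it once more
at the point $z'$. In each case the commutator is bounded by
$Cs_0^{-2}\eta(x)\leq Ce^{14n}\eta(x)$, as required.

\section{States of low energy}
\label{s4}

We first prove an abstract inequality of virial type. It involves only one
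commutator, and only between damped states, so approximate locality will be
enough to apply it.

\lemma
\label{l3}
{\it Let $W\geq1$ be self-adjoint, and let $Z$ be a bounded operator such that
$\dv{W\Psi}{Z^*\Psi}$ is real for all $\Psi\in\mathrm{Dom}\,W$. Put
$D=i(Z-Z^*)$ and $\kappa=\|W^{-1}[Z^*,Z]W^{-1}\|$. If
$\Psi\in\mathrm{Dom}\,W$ is a unit vector and $w=\dv{\Psi}{(W-1)\Psi}<1$, then
$\dv{\Psi}{D\Psi}^2\leq4\kappa w$.

Proof.} Suppose first that $\kappa<1$. Let $b$ be the bottom of the spectrum of
$W-D$. Choose unit vectors $\Psi_j$ with $(W-D-b)\Psi_j\to0$, and denote
expectations in $\Psi_j$ by $\langle\cdot\rangle_j$. We take the scalar product
of this vector with $Z^*\Psi_j$ and pass to the imaginary part. The term with
$W$ drops out, and we get
$$
\langle D^2\rangle_j+b\langle D\rangle_j=\langle[Z^*,Z]\rangle_j+o(1).
$$
Substituting $D\Psi_j=(W-b)\Psi_j+o(1)$ gives
$$
\|W\Psi_j\|^2-b\langle W\rangle_j\leq\kappa\|W\Psi_j\|^2+o(1).
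$$
Since $\|W\Psi_j\|^2\geq\langle W\rangle_j\geq1$, it follows that
$b\geq1-\kappa$. For general $Z$, we apply this to $tZ$ with real $t$. It gives
$t\dv{\Psi}{D\Psi}\leq w+t^2\kappa$ whenever $t^2\kappa<1$, and it remains to
optimize over $t$.

\medskip
In the next two lemmas, $X$ is a detector, $\ell=200n\sigma$,
$0<E\leq1/100$, and
$$
u(x)=\dv{\Psi}{X(x)\Psi},\qquad \Pi_E\Psi=\Psi,\quad\|\Psi\|=1.
$$

\lemma
\label{l4}
{\it For all $t$ and all $\mu=0,\ldots,d-1$,
\begin{equation}
\int|\partial_\mu u(t,\bx)|^2\,\di\bx\leq C\ell^{d-3}\sigma E.
\label{grad}
\end{equation}

Proof.} Let $v=(1,\mathbf v)$ with $|\mathbf v|\leq1/2$, and let
$H_v=H+\mathbf{vP}$. Then $H/2\leq H_v\leq3H/2$. For finitely many real $c_j$,
$j\in\Z^{d-1}$, put
$$
Y=\sum\nolimits_jc_jX(t,\bx+\ell j),\qquad Z=Y(-16iv),\qquad W=e^{32H_v}.
$$
For $\Phi\in\mathrm{Dom}\,W$, the number
$\dv{W\Phi}{Z^*\Phi}=\dv{W^{1/2}\Phi}{YW^{1/2}\Phi}$ is real. Also,
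$W\geq e^{16H}$. We estimate the diagonal terms of $[Z^*,Z]$ by~(\ref{X1}). By
(\ref{X2}), a term with $j\neq j'$ contributes at most
$C|c_jc_{j'}|e^{14n-20n|j-j'|}$ to $\kappa$. Since $\sigma\leq e^n$, we obtain
$\kappa\leq C\sum c_j^2/n^2\sigma$. Moreover, $w\leq e^{48E}-1<1$.
Lemma~\ref{l3} therefore gives
$$
\sum\nolimits_j|\Delta u(t,\bx+\ell j)|^2\leq\frac{CE}{n^2\sigma},\qquad
\Delta u(x)=u(x-16iv)-u(x+16iv).
$$
Integrating over a cell of the lattice, we get~(\ref{grad}) with $\Delta u$ in
place of $\partial_\mu u$.

The bounded function $\tau\to u(x+\tau v)$ has spectrum in $[-1,1]$, and
$\omega/\sinh(16\omega)$ is smooth. Hence the derivative $\partial_vu$ is the
convolution of $\Delta u$, along the direction $v$, with a fixed Schwartz
function. So~(\ref{grad}) holds for $\partial_vu$. The admissible vectors $v$
span $\R^d$, which proves the lemma.

\lemma
\label{l5}
{\it Let $d\geq3$. For every $0<\delta<1$,
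\begin{equation}
|u(x)-u(y)|\leq\delta+C_\delta\bigl[\sigma E\log(2+|x-y|)\bigr]^{1/2}.
\label{osc}
\end{equation}
Furthermore,
\begin{equation}
\|(\Pi_E-\Pi_0)X\Omega\|^2\leq C(\ell E)^{d-2}.
\label{clu}
\end{equation}

Proof.} Let $\psi$ be a smooth radial probability density in the unit ball of
$\R^{d-1}$, let $\psi_r$ be its rescaling to radius $r$, and let $u_r$ be the
spatial convolution $u*\psi_r$. By~(\ref{X1}), $|\partial_\mu u|\leq C/\ell$.
Hence $|u-u_r|\leq\delta/2$ for $r=c\delta\ell$. Put $r'=r+|x-y|$. By Gauss's
theorem, $\psi_r-\psi_{r'}$ is the divergence of a vector field supported in
$|\bx|\leq r'$ and bounded by $C(r+|\bx|)^{2-d}$. For $d\geq3$, the squared
$L^2$-norm of this field is at most $Cr^{3-d}\log(2r'/r)$. So~(\ref{grad})
gives
$$
|u_r-u_{r'}|^2\leq C_\delta\,\sigma E\log(2+|x-y|).
$$
It also gives $|\partial_\mu u_{r'}|^2\leq C(r')^{1-d}\ell^{d-3}\sigma E$,
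whence $|u_{r'}(x)-u_{r'}(y)|^2\leq C_\delta\,\sigma E$. These estimates
prove~(\ref{osc}).

The spatial Fourier transform of $\partial_0u$ is supported in
$|\mathbf p|\leq2E$. By~(\ref{grad}) and the Schwarz inequality,
$|\partial_0u(0)|^2\leq C\ell^{d-2}E^d$. Since $\Psi$ is arbitrary, this bounds
$\|\Pi_E[H,X]\Pi_E\|^2$, and hence $\|H\Pi_EX\Omega\|^2$. Therefore
$\|(\Pi_E-\Pi_{E/2})X\Omega\|^2\leq C(\ell E)^{d-2}$. Summation over dyadic
energies yields~(\ref{clu}).

\section{Decoupling of rare events}
\label{s5}

\theorem
\label{t1}
{\it Let $d\geq3$ and $0<\vartheta<1/2$. There is $L_0$, depending only on $d$
and $\vartheta$, with the following property. Let $\nu$ be an ergodic Euclidean
measure, let $L\geq L_0$, and let the points $x_1,\ldots,x_N$ satisfy
$$
x^0_{i+1}-x^0_i\geq L,\qquad |x_i-x_j|\leq L^2.
$$
If $\mathcal A_i$ is an event localized in the unit ball centered at $x_i$,
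then}
\begin{equation}
\nu(\mathcal A_1\cap\ldots\cap\mathcal A_N)\leq
\prod_{i=1}^N\Bigl(2L\,\nu(\mathcal A_i)^\vartheta+e^{-L^{1/4}}\Bigr).
\label{dec}
\end{equation}

It suffices to consider $\vartheta=1/(2+6\epsilon)$ with $0<\epsilon<1$.
Throughout this section, $L$ is large, and $o(1)$ denotes a quantity that tends
to zero as $L\to\infty$ at a rate depending only on $d$ and $\epsilon$. We use
detectors whose data satisfy
\begin{equation}
\|F\|_{L^2(\nu)}\leq e^{-(1+3\epsilon)n},\qquad
\log L\leq n\leq L^{1/4},\qquad\sigma_0\leq\sigma\leq L.
\label{par}
\end{equation}
By~(\ref{X0}), $\dv{\Omega}{X\Omega}\leq4e^{-\epsilon n}=o(1)$.

Before proving the theorem, we show that a long time average of such a detector
is small in the vacuum with overwhelming probability. Choose a probability
density $\rho$ on $\R$ whose Fourier transform is supported in $[-1,1]$ and
which satisfies $|\rho(t+iy)|\leq Ce^{-c|t|^{1/2}}$ for $|y|\leq1$. The squared
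Fourier transform of a suitable even bump function of Gevrey class $2$ will do.
Put
$$
Q_r=\int\rho(t)X(rte_0)\,\di t.
$$
Then $0\leq Q_r\leq1$, the operator $Q_r$ changes the energy by at most $1/r$,
and $\|Q_r(iy,\bx)\|\leq C$ for $|y|\leq r$. Let $Z$ be $a$, $\hat G$ with
$G\in\mathcal B$, or $Q_{r_1}$ with $r_1\leq r$. Then
\begin{equation}
\|[Q_r(iy,\bx),Z]\|_{(16)}\leq e^{-r}\qquad
(r\geq L,\ \ |y|\leq r,\ \ |\bx|\geq r^4/2).
\label{far}
\end{equation}
Indeed, we can put the imaginary shift into $\rho$. Where the integration
variables satisfy $|t|\leq r^{5/2}$, the bound~(\ref{X2}) is at most
$Ce^{-cr^3}$. The remaining region has weight at most $C\exp(-cr^{5/4})$. There
the commutator is bounded by a constant, because $X$ is bounded on $\Hs_p$,
$|p|\leq16$, by~(\ref{X1}).

\lemma
\label{l6}
{\it Let $d\geq3$, let $\nu$ be ergodic, and assume~$(\ref{par})$. Put
$r=L^{10}$ and $k=\lceil L^2\rceil$. Then $\|Q_r^k\Omega\|\leq20^{-k}$ for
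large $L$.

Proof.} Suppose the contrary, and let $\Theta=Q_r^k\Omega/\|Q_r^k\Omega\|$. By
H\"older's inequality for the spectral measure of $Q_r$,
$$
\dv{\Theta}{Q_r\Theta}\geq\|Q_r^k\Omega\|^{1/k}>1/20.
$$
The energy of $\Theta$ is at most $E=k/r\leq2L^{-8}$. Put $r'=\exp(L^3)$ and
$Q'=Q_{r'}(\bx)$ with $|\bx|=(r')^4$. Since $\sigma E\log r'=o(1)$,
estimate~(\ref{osc}) gives
\begin{equation}
\dv{\Theta}{Q'\Theta}\geq1/20-o(1).
\label{low}
\end{equation}
On the other hand, we can commute $Q'$ through $Q_r^k$ using~(\ref{far}),
because all vectors that occur have energy less than one. This gives
$\|Q'Q_r^k\Omega-Q_r^kQ'\Omega\|\leq Cke^{-r'}$. By~(III) and~(\ref{clu}),
$$
\|Q'\Omega-\dv{\Omega}{X\Omega}\Omega\|\leq\|(\Pi_{1/r'}-\Pi_0)X\Omega\|
\leq C(\ell/r')^{1/2}.
$$
Consequently,
$$
\|Q'\Theta\|\leq\dv{\Omega}{X\Omega}
+C\,20^k\bigl(ke^{-r'}+(\ell/r')^{1/2}\bigr)=o(1),
$$
which contradicts~(\ref{low}).

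\medskip
{\it Proof of Theorem~$\ref{t1}$.} Translate $\mathcal A_i$ to the origin, and
let $F_i\in\mathcal B$ be the indicator of the union of this event with its
time reflection. Define $n_i$ by
$$
e^{-n_i}=\max\bigl((2\nu(\mathcal A_i))^\vartheta,\,e^{-L^{1/4}}\bigr).
$$
If $n_i<\log L$, then the $i$th factor in~(\ref{dec}) exceeds one, and we omit
this event. We can thus assume that every pair $F_i,n_i$ satisfies the first
two conditions in~(\ref{par}). Since $N\leq L+1$, we have $\sum n_i\leq k$,
with $k$ as in Lemma~\ref{l6}. Put $\Psi_{N+1}=\Omega$ and
$$
\Psi_j=e^{-LH/2}\hat F_j(\bx_j)e^{-t_jH}\Psi_{j+1},
$$
where $t_j=x^0_{j+1}-x^0_j-L/2$ for $j<N$ and $t_N=L/2$. The left-hand side
of~(\ref{dec}) is at most $\dv{\Omega}{\Psi_1}$. So it is enough to prove
\begin{equation}
\|\Psi_j\|\leq\exp\Bigl(-\sum\nolimits_{i\geq j}n_i\Bigr)
\label{ind}
\end{equation}
for all $j$.

Suppose that~(\ref{ind}) holds for $j+1$ and fails for $j$. We translate the
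configuration so that $\bx_j=0$, and write $F=F_j$, $n=n_j$. By~(\ref{a2}), for
one of the two values $t_*=t_j\pm100$ the vectors
$$
\Xi=\exp\Bigl(\sum\nolimits_{i>j}n_i\Bigr)e^{-t_*H}\Psi_{j+1},\qquad\Phi=a\Xi
$$
satisfy
\begin{equation}
\|\Xi\|_{\Hs_2}\leq1,\qquad\|\Phi\|\leq C,\qquad\|e^{-LH/4}\Phi\|\geq e^{-n}.
\label{Phi}
\end{equation}
We derive a contradiction in three steps.

{\it Step $1$. A state of low energy.} Put $\lambda=\log L$ and
$m=n\lambda^{-2/3}\geq\lambda^{1/3}$. The geometric progression with ratio
$\lambda$ starting at $L^{1/2}$ makes at least $\lambda/(3\log\lambda)$ steps
before passing $L/4$. By~(\ref{Phi}), it has two consecutive terms $y_0$ and
$y_1=\lambda y_0\leq L/4$ for which
\begin{equation}
\|e^{-y_0H}\Phi\|\leq e^m\|e^{-y_1H}\Phi\|.
\label{dbl}
\end{equation}
Define
$$
\Psi=\frac{e^{-y_1H}\Phi}{\|e^{-y_1H}\Phi\|},\qquad E=\frac{3m}{y_1},\qquad
\tau=\frac{y_1}{\lambda^{1/2}},\qquad\sigma=\frac{\tau}{\epsilon n}.
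$$
Then $L^{1/4}\leq\sigma\leq L$ and $E=o(1)$. Moreover,
\begin{equation}
\|(1-\Pi_E)\Psi\|\leq e^{m-E(y_1-y_0)}\leq e^{-m}=o(1),\qquad
\sigma E=3\epsilon^{-1}\lambda^{-7/6}.
\label{en}
\end{equation}
Let $X$ be the detector of $F$ with parameters $n,\sigma$.

{\it Step $2$. The detector responds to $\Psi$.} For $\Psi'\in\Hs_4$, we have
$\dv{\Psi'}{U(x)\Phi}=\dv{a(x)\Psi'}{U(x)\Xi}$. Hence
$$
\int g(x)\,|\dv{\Psi'}{U(x)\Phi}|^2\,\di x\leq\|A^{1/2}\Psi'\|^2.
$$
This inequality extends to the form domain of $A$, for which $\Hs_4$ is a core.
Let $\Psi'$ be any unit vector in the range of $\mathbf 1(A\leq s_1)$. For
$|x^0|\leq\tau$ and $|\bx|\leq\sigma$, we have
$g(x)\geq c\sigma^{-d}e^{-\epsilon n}$. So there is a point $\bx$ with
$|\bx|\leq\sigma$ such that the function
$f(z)=\dv{\Psi'}{e^{izH}U(\bx)\Phi}$ satisfies
$$
\int_{-\tau}^\tau|f(t)|^2\,\di t\leq C\tau e^{-(2+3\epsilon)n}.
$$
In the upper half-plane, $f$ is holomorphic and bounded by $C$. For
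$|t|\leq\tau/2$, the harmonic measure of the point $t+iy_0$ has density at most
$1/y_0=\lambda^{1/2}/\tau$, and gives mass $1-O(\lambda^{-1/2})$ to
$[-\tau,\tau]$. By subharmonicity of $\log|f|$ and Jensen's inequality,
$$
\log|f(t+iy_0)|\leq\frac{1-o(1)}2
\log\bigl(C\lambda^{1/2}e^{-(2+3\epsilon)n}\bigr)+C\leq-(1+\epsilon)n.
$$

Now consider $f_1=f/\|e^{-y_1H}\Phi\|$ in the half-plane
$\mathrm{Im}\,z\geq y_0$. By~(\ref{dbl}), $|f_1|\leq e^m$ there.
By~(\ref{Phi}), $|f_1|\leq e^{-\epsilon n}$ on the boundary segment
$|\mathrm{Re}\,z|\leq\tau/2$. Seen from $iy_1$, this segment has harmonic
measure at least $c\lambda^{-1/2}$. Since $n\geq\lambda$, we obtain
$$
|\dv{\Psi'}{U(\bx)\Psi}|=|f_1(iy_1)|\leq
\exp\bigl(n\lambda^{-2/3}-c\epsilon n\lambda^{-1/2}\bigr)=o(1).
$$
By~(\ref{en}), $\|U(\bx)\Psi-\Psi\|=o(1)$. Thus
$\|\mathbf 1(A\leq s_1)\Psi\|=o(1)$, and~(\ref{X0}) gives
\begin{equation}
\dv{\Psi}{X\Psi}\geq1/2-o(1).
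\label{resp}
\end{equation}

{\it Step $3$. The detector at a large distance.} Let $r=L^{10}$ and
$Q=Q_r(\mathbf y)$ with $|\mathbf y|=r^4$. By~(\ref{en}),
$\sigma E\log r=o(1)$. Applying~(\ref{osc}) to the normalized vector
$\Pi_E\Psi$, we deduce from~(\ref{resp}) that
\begin{equation}
\dv{\Psi}{Q\Psi}\geq1/2-o(1).
\label{resp2}
\end{equation}

On the other hand, $\Psi=\mathcal N B\Omega$, where
$\mathcal N\leq\exp\sum n_i\leq e^k$ and $\|B\|\leq C$. The operator $B$ is a
product of $a$, the $\hat F_i(\bx_i)$ with $i>j$, and factors $e^{-tH}$ of total
time $T\leq2L^2$. Each of the operators $a$ and $\hat F_i(\bx_i)$ can be given
its own factor $e^{-16H}$ on both sides. We move $Q$ through this product,
using~(\ref{far}) and the identity $Q(z)e^{-tH}=e^{-tH}Q(z-ite_0)$. The result
is
$$
\|QB-B\tilde Q\|\leq CNe^{-r},\qquad\tilde Q=Q(-iTe_0),\quad\|\tilde Q\|\leq C.
$$
The vector $Q^k\Omega$ has energy at most $k/r$, and
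$\tilde Q^k\Omega=e^{TH}Q^k\Omega$. Lemma~\ref{l6} therefore gives
$$
\|Q^k\Psi\|\leq Ce^k\bigl(e^{Tk/r}20^{-k}+kNC^ke^{-r}\bigr)\leq C(e/20)^k.
$$
Hence $\dv{\Psi}{Q\Psi}\leq\|Q^k\Psi\|^{1/k}\leq e/20+o(1)$. For large $L$,
this contradicts~(\ref{resp2}). So~(\ref{ind}) holds for all $j$, and
Theorem~\ref{t1} follows.

\medskip
{\bf Example 1.} Theorem~\ref{t1} is false for $d=2$. Take the free field of
mass $\mu$ and a test function $h$ in the unit ball with $\int h\neq0$. Let
$\mathcal A_i$ be the event that $\phi(h)_{x_i}$ exceeds a threshold, chosen so
that $\nu(\mathcal A_i)=L^{-2/\vartheta}$. As $\mu\to0$, the correlation
coefficients of these Gaussian variables tend to one. The left-hand side
of~(\ref{dec}) then tends to $L^{-2/\vartheta}$, whereas the right-hand side is
at most $(3/L)^N$.

\section{Reconstruction theorem}
\label{s6}

For functionals $S_N$ on ${}^0\mathcal S(\R^{dN})$ with $S_0=1$, the conditions
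of~\cite{OS2} are as follows.
\begin{itemize}
\item[E0$'$] (Linear growth) The bound~(\ref{lg}) holds.
\item[E1] (Invariance) Each $S_N$ is invariant under Euclidean motions.
\item[E2] (Positivity) $\sum_{N,M}S_{N+M}(\theta f_N^*\otimes f_M)\geq0$ for
every finite sequence of Schwartz functions $f_N$ supported in
$0\leq x_1^0\leq\ldots\leq x_N^0$. Here $*$ means complex conjugation together
with reversal of the order of the arguments.
\item[E3] (Symmetry) Each $S_N$ is invariant under permutations.
\item[E4] (Clustering) For $f_N,g_M$ as in E2, the value
$S_{N+M}(\theta f_N^*\otimes g_M)$ tends to $S_N(\theta f_N^*)S_M(g_M)$ when
$g_M$ is translated to infinity in a spatial direction.
\end{itemize}
We use two results of~\cite{OS2}, whose proofs do not depend on the dimension.
\begin{itemize}
\item[(A)] A sequence satisfying E0$'$ and E1--E3 consists of the Schwinger
functions of a unique sequence of Wightman functions. These are tempered
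distributions satisfying Poincar\'e invariance, positivity, locality, and the
spectral condition. If E4 holds, then the vacuum is unique.
\item[(B)] The same is true if E0$'$ is replaced by the following condition.
Each $S_N$ is continuous and, in the difference variables at ordered times, is
the Laplace transform of a tempered distribution supported at nonnegative
energies.
\end{itemize}

Suppose that $\E|\phi(f)|^q<\infty$ for all $f\in\mathcal D(\R^d)$. By the
closed graph theorem and translation invariance, after dividing $\phi$ by a
constant we have, for some integer $s$,
\begin{equation}
\|\phi(f)\|_{L^q(\nu)}\leq\|f\|_{C^s}
\quad\mbox{whenever $f$ is supported in a unit ball.}
\label{mom}
\end{equation}
From now on, constants depend only on $d$, $q$, and $s$.

\lemma
\label{l7}
{\it Let $d\geq3$, and let $\nu$ be an ergodic Euclidean measure
satisfying~$(\ref{mom})$ with $q>2$. There are constants $\Lambda_0,C$ with the
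following property. If $\Lambda\geq\max(N,\Lambda_0)$,
$\Lambda^{-1}\leq|x_i-x_j|\leq\Lambda$ for $i\neq j$, and $f_i$ is supported in
the ball of radius $\Lambda^{-5}$ about $x_i$, then
$$
\E\prod\nolimits_{i=1}^N|\phi(f_i)|\leq
\Lambda^{CN}\prod\nolimits_{i=1}^N\|f_i\|_{C^s}.
$$

Proof.} We can assume $\|f_i\|_{C^s}=1$. The unit vectors whose scalar product
with a given unit vector has modulus less than $\delta$ form a set of measure at
most $C\delta$. So we can choose the time axis in such a way that
$|x_i^0-x_j^0|\geq cN^{-2}|x_i-x_j|\geq c\Lambda^{-3}$ for all $i\neq j$.

Fix $\vartheta<1/2$ with $q'=\min(q\vartheta,2)>1$. For integers $k_i\geq0$,
let $p(k_1,\ldots,k_N)$ be the probability that $|\phi(f_i)|\geq e^{k_i}$ for
every $i$ with $k_i\geq1$. Put
$$
k=\sum k_i,\qquad L=(\Lambda(k+2))^6,\qquad r=\Lambda^{-4}/L.
$$
A partition of unity splits $f_i$ into at most $Cr^{-d}$ functions, each
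supported in a ball of radius $r$ and of $C^s$-norm at most $Cr^{-s}$. If
$|\phi(f_i)|\geq e^{k_i}$, then the value of $\phi$ on one of the pieces has
modulus at least $cr^de^{k_i}$. By~(\ref{mom}), each such event has probability
at most $L^Ce^{-qk_i}$.

For $\Lambda_0$ large, the centers of small balls belonging to different $i$
differ in time by at least $\Lambda^{-4}=Lr$, and their distances are at most
$2\Lambda\leq L^2r$. A dilation takes an ergodic Euclidean measure to another
one, so Theorem~\ref{t1} applies with $r$ as the unit of length. Summing over
the choices of the pieces and using $L^{1/4}\geq2k$, we get
$p(k_1,\ldots,k_N)\leq L^{CN}e^{-q'k}$. Consequently,
$$
\E\prod_i|\phi(f_i)|\leq\sum_{k_1,\ldots,k_N}e^{k+N}p(k_1,\ldots,k_N)
\leq\Lambda^{CN}\sum_{k=0}^\infty(k+2)^{CN}e^{-(q'-1)k}.
$$
The last sum is at most $(CN)^{CN}$. Since $N\leq\Lambda$, this proves the
lemma.

\medskip
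We come to the main result.

\theorem
\label{t2}
{\it Let $d\geq3$, and let $\nu$ be an ergodic Euclidean measure on
$\mathcal D'(\R^d)$. Suppose that $\E|\phi(f)|^q<\infty$ for some $q>2$ and all
$f\in\mathcal D(\R^d)$. Then $\phi(f_1)\cdots\phi(f_N)$ is integrable for every
$N$ and all $f_i\in\mathcal D(\R^d)$ with pairwise disjoint supports. The
expectations of these products extend uniquely to continuous functionals $S_N$
on ${}^0\mathcal S(\R^{dN})$, which satisfy the linear growth condition
{\rm E0$'$} and {\rm E1--E4}. They are therefore the Schwinger functions of a
tempered Wightman field with a unique vacuum.

Proof.} We normalize $\phi$ so that~(\ref{mom}) holds. Integrability follows
from Lemma~\ref{l7} by a partition of unity. The same lemma gives the extension
to ${}^0\mathcal S(\R^{dN})$ and the bound~(\ref{lg}), with constants depending
only on $d,q,s$; the details are in Appendix~A. Conditions E1 and E3 are
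immediate.

By continuity, it suffices to check E2 and E4 on finite sums of tensor products
of functions with disjoint compact supports in $x^0>0$. Let $G,G'$ be the
corresponding polynomials in $\phi$. We already know that
$\overline{\theta G}\,G'_{\bx}$ is integrable. Put
$G^{(M)}=G\,\mathbf 1(|G|\leq M)$. By dominated convergence, the vectors
$[G^{(M)}]$ have a limit $[G]\in\Hs$, and
$$
\E(\overline{\theta G}\,G'_{\bx})=\dv{[G]}{U(\bx)[G']}.
$$
This gives E2 and, by~(III), also E4. The last assertion is statement~(A).

\medskip
{\bf Example 2.} The restriction to disjoint supports cannot be removed. Add to
a massive free field an independent compound Poisson white noise whose jumps
have a finite third moment and an infinite fourth moment. The resulting measure
satisfies the hypotheses of Theorem~\ref{t2}, but $\E\phi(f)^4=\infty$ for
$f\neq0$.

\medskip
When all moments exist, ergodicity is not needed for the reconstruction, however
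fast the moments grow.

\theorem
\label{t3}
{\it Let $d\geq3$, and let $\nu$ be a Euclidean measure on $\mathcal D'(\R^d)$
all of whose moments are finite. Then these moments, restricted to
noncoincident points, are the Schwinger functions of a tempered Wightman field,
possibly with a degenerate vacuum.

Proof.} By the closed graph theorem, translation invariance, and H\"older's
inequality, the moments $S_N$ are tempered distributions. They satisfy E1--E3.
By Appendix~B, $\nu=\int\nu_\xi\,\di\pi(\xi)$, where $\pi$ is a probability
measure and the $\nu_\xi$ are ergodic Euclidean measures.

Fix $N$, and let $\psi\in\mathcal D(\R^d)$ equal one on the unit ball. We apply
the closed graph theorem in $L^{4N}(\nu)$ and expand $\psi\phi$ in a Fourier
series. This shows that the Sobolev norm $\|\psi\phi\|_{H^{-s}}$ belongs to
$L^{4N}(\nu)$ for some integer $s$. Put
$$
M(\xi)=1+C\Bigl(\int\|\psi\phi\|^4_{H^{-s}}\,\di\nu_\xi\Bigr)^{1/4}.
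$$
Then $\int M^N\di\pi<\infty$. For $C$ large, the field $\phi/M(\xi)$ under
$\nu_\xi$ satisfies~(\ref{mom}) with $q=4$. Let $S^\xi_j$ be the Schwinger
functions of $\nu_\xi$. By the proof of Theorem~\ref{t2}, the sequence
$M(\xi)^{-j}S_j^\xi$ satisfies E0$'$ with constants independent of $\xi$. So the
mixture
$$
S'_j=\int M^{N-j}S_j^\xi\,\di\pi\Big/\int M^N\,\di\pi,\qquad j=0,1,\ldots,
$$
satisfies E0$'$ and E1--E3. Its $N$th member is a positive multiple of $S_N$.
By~(A), $S_N$ has the Laplace representation required in~(B). Since $N$ is
arbitrary, statement~(B) completes the proof.

\section{Conclusion}
\label{s7}

In three or more dimensions, a construction of a Euclidean measure need not
keep track of how its estimates depend on the order of the correlation
functions. For instance, suppose that reflection positive lattice measures
converge weakly to a Euclidean invariant measure with finite moments. By
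Theorem~\ref{t3}, the limit defines a Wightman field. If it is ergodic, a
finite third moment is enough.

The results also bear on the question left aside in~\cite{Smirnov}. Within the
class of Euclidean measures with finite moments, there is no infrared singular
theory for which a weaker version of the linear growth condition would be
needed: the Wightman functions are always tempered.

The dimension enters only through Lemma~\ref{l5}, and Example~1 shows that the
method does not apply for $d=2$. The measure is needed to form bounded
functions of the field. We do not know whether, for $d\geq3$, the linear growth
condition can be dropped for fields that are not random distributions, or
whether $q=2$ suffices in Theorem~\ref{t2}.

\section*{Appendix~A. Derivation of the bound~(\ref{lg}) from Lemma~\ref{l7}}

Put $s'=s+d+1$. Let $h$ be a smooth function supported in a product of $N$
cubes of side $c\Lambda^{-5}$, with centers as in Lemma~\ref{l7}. We expand $h$
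in a Fourier series on the product of the doubled cubes, and multiply each term
by a tensor product of cutoff functions. Lemma~\ref{l7} applies to every term,
and the series is summable with the help of $s'$ derivatives in each of the $N$
arguments. Hence $S_N$ is a distribution on the set of noncoincident points,
and
\begin{equation}
|S_N(h)|\leq\Lambda^{CN}\|h\|_{C^{s'N}}.
\label{ker}
\end{equation}

Let $\chi$ be a function of Gevrey class $2$ on $\R^d$ that equals one for
$|x|\leq1$ and zero for $|x|\geq2$. Put $\Lambda_l=2^l\max(N,\Lambda_0)$,
$\psi_{-1}=0$, and
$$
\psi_l(x)=\prod_i\chi(8x_i/\Lambda_l)
\prod_{i<j}\bigl(1-\chi(\Lambda_l(x_i-x_j)/2)\bigr),\qquad l\geq0.
$$
A Gevrey partition of unity in each argument splits $\psi_l-\psi_{l-1}$ into at
most $\Lambda_l^{CN}$ pieces to which~(\ref{ker}) applies with
$\Lambda=\Lambda_l$. Since $N\leq\Lambda_l$, their derivatives of order at most
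$s'N$ are bounded by $\Lambda_l^{CN}$. Thus, for some integer $C_1$,
$$
|S_N((\psi_l-\psi_{l-1})f)|\leq\Lambda_l^{C_1N}
\sup|\partial^\mu f(x)|,
$$
where the supremum is over $|\mu|\leq s'N$ and
$x\in\mathrm{supp}\,(\psi_l-\psi_{l-1})$.

Let $l\geq1$. At every point of this support, either $|x|\geq\Lambda_l/16$ or
$|x_i-x_j|\leq8/\Lambda_l$ for some $i\neq j$. For
$f\in{}^0\mathcal S(\R^{dN})$ and any positive integer $p$, the supremum is
therefore at most $(C/\Lambda_l)^{pN}|f|_{(s'+p)N}$. In the first case this
follows from the decay of $f$, and in the second from Taylor's formula in $x_i$.
We take $p=C_1+1$ and sum over $l\geq0$. The result is
$$
|S_N(f)|\leq(CN)^{CN}|f|_{(s'+p)N},
$$
which is a bound of the form~(\ref{lg}). The extension is unique because
functions with compact support in the set of noncoincident points are dense in
${}^0\mathcal S(\R^{dN})$.

\section*{Appendix~B. Ergodic decomposition}

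The decomposition into pure phases is classical~\cite{Fr76,GJ}. We recall the
argument to show that it needs no regularity assumption. Let $\mathcal I$ be
the $\sigma$-algebra of events invariant under time translations, modulo null
sets, and let $G\in L^2(\mathcal I)$. Since $G$ is a limit of local variables,
it is also a limit of their arbitrarily distant translates in either time
direction. So $G$ is localized in every half-space whose boundary is not
parallel to $e_0$.

Let $\theta'$ be the reflection in such a boundary. The variable
$G'=G-\theta'G$ is localized on one side of it and satisfies $\theta'G'=-G'$.
Reflection positivity gives $0\leq-\E|G'|^2$, so $\theta'G=G$. These
reflections generate the group of isometries. Hence every event in $\mathcal I$
is Euclidean invariant and is localized in $x^0>0$. Conditioning $\nu$ on such
an event therefore gives a Euclidean measure.

The space $\mathcal D'(\R^d)$ is standard Borel, so $\nu$ has regular
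conditional measures $\nu_\xi$ with respect to $\mathcal I$. Almost all of them
are ergodic under time translations. By the previous paragraph, almost all of
them satisfy the conditions of Definition~\ref{d1} for a countable dense set of
isometries and for rational combinations of the exponentials $e^{i\phi(f)}$,
with $f$ in a countable dense set. By continuity of the characteristic
functional, they are Euclidean measures.

\begin{thebibliography}{99}
\bibitem{OS1} K.~Osterwalder and R.~Schrader, Axioms for Euclidean Green's
functions, Commun. Math. Phys. {\bf 31} (1973) 83.
\bibitem{OS2} K.~Osterwalder and R.~Schrader, Axioms for Euclidean Green's
functions~II, Commun. Math. Phys. {\bf 42} (1975) 281.
\bibitem{Glaser} V.~Glaser, On the equivalence of the Euclidean and Wightman
formulation of field theory, Commun. Math. Phys. {\bf 37} (1974) 257.
\bibitem{Zin} Yu.~M.~Zinoviev, Equivalence of the Euclidean and Wightman field
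theories, arXiv:hep-th/9408009.
\bibitem{CT} F.~Constantinescu and W.~Thalheimer, Euclidean Green's functions
for Jaffe fields, Commun. Math. Phys. {\bf 38} (1974) 299.
\bibitem{NM} S.~Nagamachi and N.~Mugibayashi, Hyperfunction quantum field
theory~II, Commun. Math. Phys. {\bf 49} (1976) 257.
\bibitem{Schmidt} A.~U.~Schmidt, Euclidean reconstruction in quantum field
theory: between tempered distributions and Fourier hyperfunctions,
arXiv:math-ph/9811002.
\bibitem{Smirnov} A.~G.~Smirnov, Towards Euclidean theory of infrared singular
quantum fields, arXiv:math-ph/0205024.
\bibitem{Nelson} E.~Nelson, Construction of quantum fields from Markoff fields,
J. Funct. Anal. {\bf 12} (1973) 97.
\bibitem{Heg} G.~C.~Hegerfeldt, From Euclidean to relativistic fields and on
the notion of Markoff fields, Commun. Math. Phys. {\bf 35} (1974) 155.
\bibitem{Fr74} J.~Fr\"ohlich, Schwinger functions and their generating
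functionals~I, Helv. Phys. Acta {\bf 47} (1974) 265.
\bibitem{GJ} J.~Glimm and A.~Jaffe, {\it Quantum Physics: A Functional Integral
Point of View}, 2nd ed., Springer, New York, 1987.
\bibitem{KQR} P.~Kravchuk, J.~Qiao, and S.~Rychkov, Distributions in CFT~II.
Minkowski space, arXiv:2104.02090.
\bibitem{Herbst} I.~W.~Herbst, On canonical quantum field theories, J. Math.
Phys. {\bf 17} (1976) 1210.
\bibitem{FSS} J.~Fr\"ohlich, B.~Simon, and T.~Spencer, Infrared bounds, phase
transitions and continuous symmetry breaking, Commun. Math. Phys. {\bf 50}
(1976) 79.
\bibitem{Buchholz} D.~Buchholz, Harmonic analysis of local operators, Commun.
Math. Phys. {\bf 129} (1990) 631.
\bibitem{Borchers} H.-J.~Borchers, A remark on a theorem of B.~Misra, Commun.
Math. Phys. {\bf 4} (1967) 315.
\bibitem{KL} A.~Klein and L.~J.~Landau, From the Euclidean group to the
Poincar\'e group via Osterwalder--Schrader positivity, Commun. Math. Phys.
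{\bf 87} (1983) 469.
\bibitem{FOS} J.~Fr\"ohlich, K.~Osterwalder, and E.~Seiler, On virtual
representations of symmetric spaces and their analytic continuation, Ann. of
Math. {\bf 118} (1983) 461.
\bibitem{Maison} D.~Maison, Eine Bemerkung zu Clustereigenschaften, Commun.
Math. Phys. {\bf 10} (1968) 48.
\bibitem{Fr76} J.~Fr\"ohlich, The pure phases, the irreducible quantum fields,
and dynamical symmetry breaking in Symanzik--Nelson positive quantum field
theories, Ann. Phys. {\bf 97} (1976) 1.
\end{thebibliography}

\end{document}
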